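\documentclass[11pt]{amsart}
\usepackage{amsmath, amsthm, amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem*{thm_A}{Theorem A}
\newtheorem*{thm_B}{Theorem B}
\newtheorem*{thm_C}{Theorem C}
\newtheorem*{thm_1}{Theorem I}
\newtheorem*{thm_2}{Theorem II}
\newtheorem*{thm_3}{Theorem III}
\newtheorem*{thm_4}{Theorem IV}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{example}{Example}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{setting}{Setting}[section]
\newtheorem{fact}{Fact}[section]

\newcommand{\IR}{\mathbb R}
\newcommand{\IZ}{\mathbb Z}
\newcommand{\IC}{\mathbb C}
\newcommand{\IA}{\mathbb A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cP}{\mathcal P}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Diff}{\mathrm{Diff}}
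\newcommand{\Ham}{\mathrm{Ham}}
\newcommand{\Symp}{\mathrm{Symp}}
\newcommand{\eu}{\mathrm{eu}}
\newcommand{\e}{\varepsilon}
\renewcommand{\phi}{\varphi}

\begin{document}

\title[Area-preserving diffeomorphism groups of open surfaces]{The non-perfectness of area-preserving diffeomorphism groups of open surfaces and the Milnor--Wood inequality for the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the group of area-preserving diffeomorphisms of the plane is not perfect, in contrast with McDuff's theorem in dimensions at least three. We also show that flat plane bundles with area-preserving holonomy satisfy the Milnor--Wood inequality, which fails without the area condition. Both results hold for homeomorphisms. The non-perfectness extends to all open surfaces and to open symplectic balls of every dimension.
\end{abstract}

\maketitle

\tableofcontents

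\section{Introduction and statement of results}

A group is \emph{perfect} if each of its elements is a product of commutators. It is \emph{uniformly perfect} if the number of commutators can be bounded, and the least bound is denoted by $cld$. For smooth diffeomorphisms with compact support, perfectness is due to Thurston \cite{Th}, and the uniform version was taken up by Burago, Ivanov and Polterovich \cite{BIP} and Tsuboi \cite{Ts}. On an open manifold one may also drop the condition on supports. The two questions then become closely related, because a diffeomorphism has to be treated on infinitely many compact pieces at once. Let $\Diff(M)_0$ be the group of all $C^\infty$ diffeomorphisms of $M$ isotopic to the identity.

\begin{thm_A}\mbox{}
\begin{enumerate}
\item {\rm (McDuff \cite{Mc1})} $\Diff(M)_0$ is perfect if $M$ is the interior of a compact manifold with boundary.
\item {\rm (Fukui, Rybicki and Yagasaki \cite{FRY})} $cld\,\Diff(M)_0\le 8$ for every open manifold $M$ of odd dimension, and $cld\,\Diff(\IR^n)_0\le 4$ for every $n$.
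\end{enumerate}
\end{thm_A}

The proof of (2) splits a diffeomorphism into two factors, each supported in a discrete union of compact shells, and then displaces parts of each shell. Such displacements are restricted when a volume form has to be preserved. There is still enough room in dimensions at least three.

\begin{thm_B}{\rm (McDuff \cite{Mc2})}
For $n\ge3$ the group of all diffeomorphisms of $\IR^n$ preserving a given volume form is perfect.
\end{thm_B}

The case $n=2$ was not covered in \cite{Mc2} and, to our knowledge, has remained open.

A second classical question about commutators concerns the Euler number $\eu(\Phi)$ of an action $\Phi$ of $\pi_1(\Sigma_g)$ on the plane or the circle. Here $\Sigma_g$ is the closed oriented surface of genus $g\ge1$, and all actions preserve orientation.

\begin{thm_C}\mbox{}
\begin{enumerate}
\item {\rm (Milnor \cite{Mi})} $|\eu(\Phi)|\le g-1$ for linear actions on the plane.
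\item {\rm (Wood \cite{W})} $|\eu(\Phi)|\le 2g-2$ for actions on the circle by homeomorphisms.
\item {\rm (Calegari \cite{Ca})} Every integer is the Euler number of a $C^\infty$ action on the plane if $g\ge2$, and of a $C^0$ action if $g=1$.
\end{enumerate}
\end{thm_C}

Thus Milnor's inequality has no counterpart for general nonlinear actions on the plane. We show that the preservation of area restores it. The same mechanism makes Theorem B false in dimension two.

For $0<T\le\infty$ let $P_T=\{z\in\IC\mid \pi|z|^2<T\}$, so that $P_\infty=\IR^2$. Let $\Diff^r_\Omega(P_T)$ be the group of all $C^r$ diffeomorphisms of $P_T$ which preserve orientation and area. We allow $r=0$ (homeomorphisms) and $r=\omega$ (real-analytic maps). A continuous function $\rho$ on $[0,T)$ defines the \emph{twist}
\[ t_\rho(z)=e^{2\pi i\rho(\pi|z|^2)}z . \]
Let $V_T$ be the vector space of continuous functions on $(0,T)$ modulo those which are bounded near $T$.

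\begin{thm_1}[Theorem~\ref{thm_theta}]
For $0<T\le\infty$ there is a homomorphism $\Theta:\Diff^0_\Omega(P_T)\to V_T$ such that
\[ \Theta(t_\rho)=\Big[\,A\mapsto \frac1A\int_0^A\rho(p)\,dp\,\Big]. \]
Its restriction to $\Diff^\omega_\Omega(P_T)$ is surjective. In particular, $\Diff^r_\Omega(\IR^2)$ is not perfect for any $r=0,1,\dots,\infty,\omega$.
\end{thm_1}

For example, $z\mapsto e^{i|z|^2}z$ is not a product of commutators of area-preserving homeomorphisms of the plane which preserve orientation.

\begin{thm_2}[Theorem~\ref{thm_MW}]
Every homomorphism $\Phi:\pi_1(\Sigma_g)\to\Diff^0_\Omega(\IR^2)$ $(g\ge1)$ satisfies
\[ |\eu(\Phi)|\le 2g-2, \]
and equality is attained for each $g$. The real Euler class of the discrete group $\Diff^r_\Omega(\IR^2)$ $(0\le r\le\infty)$ is bounded, and its Gromov norm is exactly $1/2$.
\end{thm_2}

No fixed point, bounded orbit or control at infinity is assumed in Theorem II.

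\begin{thm_3}[Theorem~\ref{thm_surface}]
Suppose $M$ is a connected open surface with an area form $\Omega$.
\begin{enumerate}
\item The identity component $\Diff^\infty_\Omega(M)_0$ is not perfect. It has $\IR$ as a quotient.
\item If $M$ has an isolated planar end, then the kernel of the flux homomorphism is not perfect either.
\end{enumerate}
\end{thm_3}

In higher dimensions we have the following results.

\begin{thm_4}[Theorem~\ref{thm_ball}, Example~\ref{exp_chern}]\mbox{}
\begin{enumerate}
\item For every $n\ge1$ the group $\Symp(B^{2n})_0$ of symplectomorphisms of the open ball which are symplectically isotopic to the identity maps onto $V_1$. In particular, it is not perfect.
\item For $n\ge2$ every integer is the first Chern number of a symplectic action of $\IZ^2$ on $\IR^{2n}$. Hence an inequality of Milnor--Wood type holds for symplectic actions on $\IR^{2n}$ if and only if $n=1$.
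\end{enumerate}
\end{thm_4}

Theorems I--III come from a family of quasimorphisms $r_A$ on the group of area-preserving homeomorphisms which are the identity near the origin (Theorem~\ref{thm_r}). The ratio $r_A/A$ is a mean rotation number on the disc of area $A$. Like Poincar\'e's translation number it has defect at most one, however far the homeomorphisms carry this disc.

The construction uses Viterbo's spectral invariants \cite{V1} of the circles about the origin, as in the work of Monzner, Vichery and Zapolsky \cite{MVZ}. On a disc or annulus of finite area, quasimorphisms which detect such circles are due to Entov and Polterovich \cite{EP} and to Biran, Entov and Polterovich \cite{BEP}. Theorem IV\,(1) rests on the idea of \cite{BEP}. The known bounds for these defects grow with the total area, so they say nothing about the plane.

The new estimate is Proposition~\ref{prop_one_sided}. It bounds the spectral norm of a curve in $T^*S^1$ which is confined \emph{on one side only}. For curves confined on both sides such a bound is a case of Viterbo's conjecture, proved by Shelukhin \cite{Sh}. We compare a curve with its own translates, an idea used by Guillermou and Vichery \cite{GV} and by Viterbo \cite{V2} for that conjecture on homogeneous spaces. Assembling a family of quasimorphisms into one homomorphism, and testing it on an infinite twist, is borrowed from the work on the simplicity conjecture \cite{CHS, CHMSS}.

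Two questions are not answered here. We do not know whether the kernel of $\Theta$ is the commutator subgroup, nor whether $\Symp(\IR^{2n})$ is perfect for $n\ge2$.

Section 2 fixes the notation and states the known results which we use. In Section 3 we prove the one-sided estimate and construct $r_A$, first for diffeomorphisms and then for homeomorphisms. Section 4 treats the plane and contains the proofs of Theorems I and II. General open surfaces are treated in Section 5 and higher dimensions in Section 6.

\section{Preliminaries}

\subsection{Notations} \mbox{}

Let $S^1=\IR/\IZ$ and $\IA=T^*S^1=S^1\times\IR$, with coordinates $(q,p)$ and Liouville form $\lambda=p\,dq$. Let $L_a=\{p=a\}$, and let $O=L_0$ be the zero section. We identify $\{p>0\}$ with $\IC-\{0\}$ by $z=\sqrt{p/\pi}\,e^{2\pi iq}$. Then Lebesgue measure is $dq\,dp$, the circle $L_A$ bounds the closed disc $D_A$ of area $A$, and $t_\rho(q,p)=(q+\rho(p),p)$.

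We write $\cH(T)=\Diff^0_\Omega(P_T)$ and use the following subgroups:
\begin{itemize}
\item[] $\cH_c(T)$, the elements with compact support;
\item[] $\cH^0(T)$, the elements which are the identity near $0$;
\item[] $\cK(T)=\cH_c(T)\cap\cH^0(T)$.
\end{itemize}
For $f\in\cH^0(T)$ there is a unique continuous function $\Delta_f:P_T\to\IR$ which vanishes near $0$ and satisfies $q\circ f\equiv q+\Delta_f \pmod 1$. We have $\Delta_{fg}=\Delta_f\circ g+\Delta_g$. If $k\in\cK(T)$, then outside a compact set $\Delta_k$ is a constant integer, denoted by $w(k)$.

The symbol $\Ham_c(\IA)$ denotes the group of time-one maps of compactly supported $C^\infty$ Hamiltonians on $\IA$. Let
\[ \cS=\{\phi\in\Ham_c(\IA)\mid \phi=\id \text{ on } \{p\le\delta\} \text{ for some }\delta>0\}. \]
We also regard $\cS$ as a subgroup of $\cK(\infty)$. For $\phi\in\cS$ the function $\Delta_\phi$, extended by zero, is smooth and has compact support in $\IA$.

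\subsection{Extension and approximation of area-preserving homeomorphisms} \mbox{}

\begin{fact}\label{fact_area}\mbox{}
\begin{enumerate}
\item (Oxtoby and Ulam \cite{OU}, cf.\,\cite{Fa}) Let $N$ be a closed disc or annulus. Consider two finite Borel measures on $N$ of the same total mass, which have no atoms, are positive on nonempty open sets and vanish on $\partial N$. Then some homeomorphism of $N$ fixing $\partial N$ pointwise carries one to the other.
\item (\cite{Oh, Si2}, cf.\,\cite{Mu}) An area-preserving homeomorphism of a compact surface which is the identity near the boundary is a uniform limit of area-preserving $C^\infty$ diffeomorphisms which are the identity near the boundary.
\item (Smale and Moser, cf.\,\cite{MS}) The group of compactly supported area-preserving $C^\infty$ diffeomorphisms of $\IA$ has $\pi_0=\IZ$, generated by a Dehn twist. In its identity component, $\Ham_c(\IA)$ is the kernel of the flux homomorphism to $H^1_c(\IA;\IR)=\IR$.
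\end{enumerate}
\end{fact}

\begin{defn}
A sequence $\phi_j\in\cS$ \emph{approximates} $f\in\cH^0(T)$ if all $\phi_j$ are the identity on a common neighborhood of $0$, and $\phi_j\to f$ uniformly on compact subsets of $P_T$.
\end{defn}

\begin{lem}\label{lem_approx}\mbox{}
\begin{enumerate}
\item For $f\in\cH(T)$ and $R<T$ there is $k\in\cH_c(T)$ with $k=f$ on $D_R$. Hence some $f^0\in\cH^0(T)$ agrees with $f$ outside a compact set.
\item Every $f\in\cH^0(T)$ is approximated by a sequence in $\cS$.
\item Suppose $\phi_j$, $\psi_j$ approximate $f$, $g$. Then $\phi_j\psi_j$ and $\phi_j^{-1}$ approximate $fg$ and $f^{-1}$, and $\Delta_{\phi_j}\to\Delta_f$ uniformly on compact subsets of $P_T$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Take $R'<T$ with $D_R\cup f(D_R)\subset{\rm Int}\,D_{R'}$. By the Schoenflies theorem $f|_{D_R}$ extends to a homeomorphism $F$ of $D_{R'}$ which is the identity on the boundary. On the annulus $\{R\le p\le R'\}$, Lebesgue measure and its pull-back by $F$ satisfy the assumptions of Fact~\ref{fact_area}\,(1). Correcting $F$ on this annulus gives $k$. Then put $f^0=k^{-1}f$.

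(2) Suppose $f=\id$ on $D_\delta$, and let $\delta<R<T$. Take $k$ as in (1), and apply Fact~\ref{fact_area}\,(2) to $k$ on a large annulus with inner boundary $L_{\delta/2}$. We obtain a compactly supported area-preserving diffeomorphism $\phi$ of $\IA$ which is the identity on $\{p\le\delta/2\}$ and is as close as we like to $f$ on $D_R$. By Fact~\ref{fact_area}\,(3), composing $\phi$ with a suitable twist supported far above its support gives an element of $\cS$. Now let $R\to T$.

(3) Let $C\subset P_T$ be compact, and take $R$ with $C\subset f({\rm Int}\,D_R)$. By a degree argument $C\subset\phi_j(D_R)$ for large $j$. Hence $f\phi_j^{-1}\to\id$ uniformly on $C$, and so $\phi_j^{-1}\to f^{-1}$ there. The assertion on products is clear. Finally, on $D_R$ the continuous function $\Delta_{\phi_j}-\Delta_f$ vanishes on a fixed disc about $0$ and is uniformly close to $\IZ$ for large $j$. So it is uniformly close to $0$.
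\end{proof}

\subsection{Generating functions and spectral invariants} \mbox{}

Let $N$ be a closed connected manifold. A smooth function $S:N\times\IR^m\to\IR$ is \emph{quadratic at infinity} if, for some nondegenerate quadratic form $Q$ on $\IR^m$, the difference $S-Q$ and its first derivatives are bounded. For large $b$ the Thom isomorphism identifies $H^*(N;\IZ/2)$ with the cohomology of the pair $(\{S\le b\},\{S\le-b\})$. Let $c_+(S)$ be the infimum of the numbers $c$ for which the top class of $N$ restricts nontrivially to $(\{S\le c\},\{S\le-b\})$.

\begin{fact}\label{fact_minmax} (\cite[\S\S2--3]{V1})
\begin{enumerate}
\item $c_+(S)$ is a critical value of $S$.
\item $c_+(S+F)\ge c_+(S)+\min F$ for any smooth function $F$ on $N$.
\item If $S$ and $S'$ are quadratic at infinity over $N$ and $N'$, then the function $S(x,\xi)+S'(x',\xi')$ over $N\times N'$ has $c_+\ge c_+(S)+c_+(S')$.
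\end{enumerate}
\end{fact}

Here (3) is the cup product inequality of \cite{V1}, applied to the pull-backs of $S$, $S'$ and of the two top classes.

For $\psi\in\Ham_c(\IA)$ let $\sigma_\psi$ be the compactly supported function with $d\sigma_\psi=\psi^*\lambda-\lambda$. Then
\[ \sigma_{\psi\chi}=\sigma_\psi\circ\chi+\sigma_\chi. \]
A function $S(q,\xi)$ over $S^1$, quadratic at infinity, \emph{generates} $\psi$ if the following conditions hold:
\begin{itemize}
\item[(i)] $0$ is a regular value of $\partial_\xi S$;
\item[(ii)] $(q,\xi)\mapsto(q,\partial_qS)$ is a diffeomorphism from $\{\partial_\xi S=0\}$ onto the curve $\psi(O)$;
\item[(iii)] under this diffeomorphism $S$ corresponds to $\sigma_\psi\circ\psi^{-1}$.
\end{itemize}

\begin{fact}\label{fact_gf} (\cite{Si1, V1, The}, cf.\,\cite[\S2]{MVZ})
Every $\psi\in\Ham_c(\IA)$ is generated by some $S$, and $\ell(\psi):=c_+(S)$ does not depend on the choice of $S$. Moreover:
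\begin{enumerate}
\item $\ell(\psi)=\sigma_\psi(x)$ for some $x\in O$ with $\psi(x)\in O$;
\item $\ell(\psi\chi)\le\ell(\psi)+\ell(\chi)$;
\item $\ell(\psi^{-1})=c_+(-S)$.
\end{enumerate}
\end{fact}

\subsection{The Euler class} \mbox{}

The group ${\rm Homeo}^+(\IR^2)$ is homotopy equivalent to $SO(2)$. Its universal cover is the group of pairs $(f,\Delta)$, where $\Delta$ is the germ at infinity of a continuous function with $q\circ f\equiv q+\Delta\pmod 1$. The product is $(f,\Delta)(g,\Delta')=(fg,\Delta\circ g+\Delta')$. This is a central extension by $\IZ$, and its class is the Euler class $\eu$ (cf.\,\cite{Ca}). The Euler number $\eu(\Phi)$ is the value of $\Phi^*\eu$ on $[\Sigma_g]$. Up to a conventional sign, it is the integer given by the product of the commutators of lifts of the standard generators.

The Gromov norm of a real cohomology class of a group is the infimum of the supremum norms of the cocycles representing it. By the Hahn--Banach theorem it is the least $C$ such that the class is at most $C\sum|x_i|$ in absolute value on every real cycle with coefficients $x_i$. The infimum of $\sum|x_i|$ over the real cycles representing $[\Sigma_g]$ is $4g-4$ for $g\ge1$ \cite{Gr}.

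\section{Quasimorphisms of mean rotation}

\subsection{A one-sided bound for the spectral norm} \mbox{}

\begin{prop}\label{prop_one_sided}
Suppose $A>0$, $\psi\in\Ham_c(\IA)$ and $\psi(O)\subset\{p>-A\}$. Then
\[ \ell(\psi)+\ell(\psi^{-1})\le A. \]
\end{prop}

\begin{proof}
Let $S$ generate $\psi$. Put $L=\psi(O)$ and $h=\sigma_\psi\circ\psi^{-1}|_L$. Over the torus consider the function
\[ W(q,q',\xi,\xi')=S(q,\xi)-S(q',\xi'). \]
By Facts~\ref{fact_minmax}\,(3) and \ref{fact_gf}\,(3) we have $\ell(\psi)+\ell(\psi^{-1})\le c_+(W)$. It remains to show that $c_+(W)\le A$.

(1) For small $\e>0$ choose a smooth function $F$ on $S^1$ such that $F'\le A$ everywhere and $F'=A$ outside $(-\e,\e)$. This is possible because $F'$ may be very negative inside the interval. The positive part of $F'$ has integral at most $A$, so
\[ \max F-\min F\le A. \]

(2) Let $W_F=W+F(q-q')$. At a critical point of $W_F$ the derivatives in $\xi$ and $\xi'$ vanish. So this point determines two points $(q,p)$ and $(q',p')$ of $L$. The vanishing of the derivatives in $q$ and $q'$ reads
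\[ p=-F'(q-q')=p'. \]
Since $p>-A$, we get $F'(q-q')<A$, and hence $q-q'\in(-\e,\e)$. Thus the two points of $L$ are at distance less than $\e$ in $\IA$. The critical value is
\[ h(q,p)-h(q',p)+F(q-q')\le m(\e)+\max F, \]
where $m$ is the modulus of continuity of $h$ on the compact set $L\subset\IA$.

(3) From Fact~\ref{fact_minmax}\,(1), (2) it follows that
\[ c_+(W)+\min F\le c_+(W_F)\le m(\e)+\max F. \]
Hence $c_+(W)\le A+m(\e)$, and $m(\e)\to0$ as $\e\to0$.
\end{proof}

\subsection{Diffeomorphism case} \mbox{}

\begin{setting}\label{setting_r}
For $a\ge0$ let $s_a(q,p)=(q,p-a)$. For $\phi\in\cS$ put
\[ \phi_a=s_a\,\phi\, s_a^{-1}\in\Ham_c(\IA)\qquad\text{and}\qquad r_a(\phi)=-\ell(\phi_a). \]
Let $\lambda_a=s_a^*\lambda=(p-a)\,dq$ and $\sigma^a=\sigma_\phi-a\Delta_\phi$. Then $\sigma^a$ has compact support and $d\sigma^a=\phi^*\lambda_a-\lambda_a$. Therefore $\sigma_{\phi_a}\circ s_a=\sigma^a$.
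\end{setting}

\begin{lem}\label{lem_defect}
In Setting~{\rm\ref{setting_r}}: For $A>0$ and $\phi,\psi\in\cS$,
\[ 0\le r_A(\phi\psi)-r_A(\phi)-r_A(\psi)\le A. \]
\end{lem}

\begin{proof}
The first inequality is Fact~\ref{fact_gf}\,(2). Since $\psi$ preserves $\{p>0\}$, the curve $\psi_A(O)=s_A\psi(L_A)$ lies in $\{p>-A\}$. By Proposition~\ref{prop_one_sided},
\[ \ell(\phi_A)\le\ell(\phi_A\psi_A)+\ell(\psi_A^{-1})\le\ell(\phi_A\psi_A)+A-\ell(\psi_A). \]
This is the second inequality.
\end{proof}

\begin{lem}\label{lem_mean}
In Setting~{\rm\ref{setting_r}}: We have $r_0(\phi)=0$, and for $0\le B\le A$,
\[ \int_B^A\min_{L_a}\Delta_\phi\;da\ \le\ r_A(\phi)-r_B(\phi)\ \le\ \int_B^A\max_{L_a}\Delta_\phi\;da. \]
\end{lem}

\begin{proof}
Since $\sigma_\phi=0$ on $O$, Fact~\ref{fact_gf}\,(1) gives $r_0(\phi)=0$.

(1) Let $a,b\ge0$, in either order, and put $\psi=\phi_a^{-1}\phi_b$. By Fact~\ref{fact_gf},
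\[ r_b(\phi)-r_a(\phi)\ge-\ell(\psi)=-\sigma_\psi(x') \]
for some $x'\in O$ with $x:=\psi(x')\in O$. Let $y=s_a^{-1}(x)\in L_a$ and $y'=s_b^{-1}(x')\in L_b$. The equation $\phi_a(x)=\phi_b(x')$ means that $\phi(y')=\phi(y)+(0,b-a)$. From $\phi_b=\phi_a\psi$ we obtain
\[ \sigma_\psi(x')=\sigma^b(y')-\sigma^a(y)=\big(\sigma^a(y')-\sigma^a(y)\big)-(b-a)\Delta_\phi(y'). \]

(2) Let $\gamma$ be the preimage under $\phi$ of the vertical segment from $\phi(y)$ to $\phi(y')$. Then $\int_\gamma\phi^*\lambda_a=0$. The path $\gamma$ starts on $L_a$ and has length at most $C|b-a|$, where $C$ is a Lipschitz constant of $\phi^{-1}$. Hence
\[ |\sigma^a(y')-\sigma^a(y)|=\Big|\int_\gamma\lambda_a\Big|\le C^2(b-a)^2. \]

(3) By (1) and (2) there is $y'\in L_b$ such that
\[ r_b(\phi)-r_a(\phi)\ge(b-a)\Delta_\phi(y')-C^2(b-a)^2. \]
Sum this inequality over a fine partition of $[B,A]$ and let the mesh tend to zero. Taking $a<b$ on each interval gives the lower bound. Taking $a>b$ gives the upper bound.
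\end{proof}

\subsection{Homeomorphism case} \mbox{}

\begin{thm}\label{thm_r}
Suppose $0<T\le\infty$. There are functions $r_A:\cH^0(T)\to\IR$ $(0\le A<T)$, with $r_0=0$, which satisfy the following conditions for all $f,g\in\cH^0(T)$.
\begin{enumerate}
\item $0\le r_A(fg)-r_A(f)-r_A(g)\le A$.
\item $\displaystyle\int_B^A\min_{L_a}\Delta_f\;da\le r_A(f)-r_B(f)\le\int_B^A\max_{L_a}\Delta_f\;da$ \ for $0\le B\le A<T$. In particular, $r_A(f)$ is continuous in $A$.
\item For $k\in\cK(T)$ the function $A\mapsto r_A(fk)-r_A(f)-w(k)A$ is bounded near $T$.
\end{enumerate}
\end{thm}

\begin{proof}
The first inequality of Lemma~\ref{lem_defect}, applied to $\phi\cdot\chi$ and to $(\phi\chi)\cdot\chi^{-1}$, gives
\begin{equation}\label{eq_sandwich}
r_A(\chi)\le r_A(\phi\chi)-r_A(\phi)\le-r_A(\chi^{-1})\qquad(\phi,\chi\in\cS).
\end{equation}
Suppose $\phi_j$ and $\psi_j$ both approximate $f$. By Lemma~\ref{lem_approx}\,(3), $\chi_j=\phi_j^{-1}\psi_j$ and $\chi_j^{-1}$ approximate the identity, so $\Delta_{\chi_j^{\pm1}}\to0$ uniformly on $D_A$. Lemma~\ref{lem_mean} gives $r_A(\chi_j^{\pm1})\to0$. Then \eqref{eq_sandwich} gives $r_A(\psi_j)-r_A(\phi_j)\to0$.

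Applied to two subsequences of $\phi_j$, this shows that $r_A(\phi_j)$ is a Cauchy sequence. It also shows that the limit depends only on $f$. We define $r_A(f)$ to be this limit. Conditions (1) and (2) follow from Lemmas~\ref{lem_defect} and \ref{lem_mean} by passing to the limit, using Lemma~\ref{lem_approx}\,(3).

By (1), the inequality \eqref{eq_sandwich} holds on $\cH^0(T)$. If $k\in\cK(T)$, then by (2) the functions $r_A(k)-w(k)A$ and $r_A(k^{-1})+w(k)A$ are constant for $A$ near $T$. This proves (3).
\end{proof}

\section{Area-preserving homeomorphism groups of the plane}

\subsection{Non-perfectness} \mbox{}

\begin{thm}\label{thm_theta}
Suppose $0<T\le\infty$. For $f\in\cH(T)$ take $f^0\in\cH^0(T)$ which agrees with $f$ outside a compact set, and put
\[ \Theta(f)=\big[\,A\mapsto r_A(f^0)/A\,\big]\in V_T. \]
\begin{enumerate}
\item $\Theta:\cH(T)\to V_T$ is a well-defined homomorphism, and it vanishes on $\cH_c(T)$.
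\item $\Theta(t_\rho)$ is the class of $A\mapsto\frac1A\int_0^A\rho(p)\,dp$.
\item $\Theta(\Diff^\omega_\Omega(P_T))=V_T$.
\end{enumerate}
\end{thm}

\begin{proof}
(1) The element $f^0$ exists by Lemma~\ref{lem_approx}\,(1). Any other choice has the form $f^0k$ with $k\in\cK(T)$. By Theorem~\ref{thm_r}\,(3) it gives the same class. For $fg$ we may choose $f^0g^0$, so $\Theta(fg)=\Theta(f)+\Theta(g)$ by Theorem~\ref{thm_r}\,(1). If $f$ has compact support, we may choose $f^0=\id$.

(2) Take $\rho_0$ which vanishes near $0$ and agrees with $\rho$ near $T$. Then $\Delta_{t_{\rho_0}}=\rho_0(p)$, so $r_A(t_{\rho_0})=\int_0^A\rho_0$ by Theorem~\ref{thm_r}\,(2). For $A$ near $T$ this differs from $\int_0^A\rho$ by a constant.

(3) By Whitney's approximation theorem, every class in $V_T$ is represented by a real-analytic function $v$ on $(-1,T)$. Put $\rho(p)=\frac{d}{dp}(p\,v(p))$. Then $t_\rho$ is real-analytic and $\Theta(t_\rho)=[v]$.
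\end{proof}

\begin{remark}
Let $G$ be the group of volume-preserving $C^\infty$ diffeomorphisms of $\IR^n$, and let $\overline BG$ be the homotopy fiber of $BG^\delta\to BG$. For $n\ge3$ McDuff \cite{Mc3} showed that $\overline BG$ has the homology of the classifying space $\overline B\Gamma^n_{sl}$ of framed volume-preserving Haefliger structures. This fails for $n=2$. Indeed, $\overline B\Gamma^2_{sl}$ is simply connected \cite{Ha}, while $\pi_1(\overline BG)$ is the universal cover of the connected group $G$ and so maps onto $V_\infty$.
\end{remark}

\subsection{The Milnor--Wood inequality} \mbox{}

\begin{thm}\label{thm_MW}\mbox{}
\begin{enumerate}
\item The real Euler class of the discrete group $\cH(\infty)$ has Gromov norm at most $1/2$. Hence $|\eu(\Phi)|\le2g-2$ for every homomorphism $\Phi:\pi_1(\Sigma_g)\to\cH(\infty)$ with $g\ge1$.
\item For each $g\ge1$ there is such a $\Phi$ with $|\eu(\Phi)|=2g-2$.
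\item For each $g\ge2$ there is $\Phi:\pi_1(\Sigma_{g+1})\to\Diff^\infty_\Omega(\IR^2)$ with $|\eu(\Phi)|=2g-2$. Hence the Gromov norm of the Euler class of $\Diff^r_\Omega(\IR^2)$ is $1/2$ for $0\le r\le\infty$.
\end{enumerate}
\end{thm}

\begin{proof}
(1) For each $f\in\cH(\infty)$ fix $f^0\in\cH^0(\infty)$ which agrees with $f$ outside a compact set. Then $f\mapsto(f,\Delta_{f^0})$ is a set-theoretic section of the central extension in Section 2.4. For $f_1,f_2\in\cH(\infty)$ write
\[ f_1^0f_2^0=(f_1f_2)^0\,k,\qquad k\in\cK(\infty). \]
Near infinity we have $\Delta_{f_1^0f_2^0}=\Delta_{(f_1f_2)^0}+w(k)$. So $\epsilon(f_1,f_2):=w(k)$ is a cocycle representing the Euler class.

Put $u_A(f)=r_A(f^0)/A$ and
\[ \beta_A(f_1,f_2)=\epsilon(f_1,f_2)+u_A(f_1f_2)-u_A(f_1)-u_A(f_2)-\tfrac12. \]
For each $A$ the cocycle $\beta_A$ is cohomologous to $\epsilon$, since a constant $2$-cochain is the coboundary of a constant $1$-cochain. By Theorem~\ref{thm_r}\,(3), for fixed $f_1,f_2$ and $A\to\infty$ we have
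\[ \beta_A(f_1,f_2)=\frac{r_A(f_1^0f_2^0)-r_A(f_1^0)-r_A(f_2^0)}{A}-\frac12+O(1/A). \]
By Theorem~\ref{thm_r}\,(1) it follows that $\limsup_{A\to\infty}|\beta_A(f_1,f_2)|\le1/2$.

A real $2$-cycle $c$, with coefficients $x_i$, involves only finitely many pairs. Therefore
\[ |\langle\eu,c\rangle|=\lim_{A\to\infty}|\langle\beta_A,c\rangle|\le\tfrac12\sum|x_i|. \]
Both assertions now follow from Section 2.4.

(2) For $g=1$ take the trivial action. An orientation-preserving diffeomorphism $h$ of $S^1$ acts on $\{p>0\}$ by
\[ (q,p)\mapsto\big(h(q),\,p/h'(q)\big). \]
This map preserves area and extends to a homeomorphism of $\IR^2$ fixing $0$. The lifts of its germ at infinity correspond to the lifts of $h$ to $\IR$. So an action on the circle and the induced action on the plane have the same Euler number. For $g\ge2$ a Fuchsian action has Euler number $\pm(2g-2)$.

(3) The action in (2) is smooth away from $0$. By Moser's theorem we can change each standard generator near $0$ to an element of $\Diff^\infty_\Omega(\IR^2)$. The product of the $g$ commutators of lifts of the new elements is $(k,\pm(2g-2))$, where $k$ is smooth and has compact support.

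Let $u=k^{-1}$. By Smale's theorem there is an isotopy $u_t$ from $\id$ to $u$ supported in a disc. Let $\tau$ be a translation which displaces this disc, and put
\[ h_t=\prod_{i\ge0}\tau^iu_t\tau^{-i}. \]
This product is locally finite, $h_1\in\Diff^\infty_\Omega(\IR^2)$ and $[h_t,\tau]=u_t$. Since the isotopy $u_t$ has compact support, the commutator of lifts of $h_1$ and $\tau$ is $(k^{-1},0)$. Adding $h_1$ and $\tau$ as a further pair of generators gives the required action. It shows that the Gromov norm is at least $(2g-2)/4g$ for every $g\ge2$.
\end{proof}

\section{Area-preserving diffeomorphism groups of open surfaces}

\begin{setting}\label{setting_surface}
Suppose $M$ is a connected open surface with an area form $\Omega$. Let $G=\Diff^\infty_\Omega(M)_0$ be the path component of the identity in the group of all $C^\infty$ diffeomorphisms preserving $\Omega$. Elements of $G$ fix every end of $M$. Since $M$ is open, $\Omega=d\alpha$ for some $1$-form $\alpha$. The flux homomorphism is
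\[ {\rm Flux}:G\to H^1(M;\IR),\qquad {\rm Flux}(f)=[f^*\alpha-\alpha]. \]
An end has \emph{finite area} if one of its neighborhoods has finite area.
\end{setting}

\begin{thm}\label{thm_surface}
In Setting~{\rm\ref{setting_surface}}:
\begin{enumerate}
\item There is a surjective homomorphism $G\to\IR$.
\item If $M$ has an isolated planar end, then ${\rm Ker}\,{\rm Flux}$ maps onto $V_T$ for some $T$.
\end{enumerate}
\end{thm}

\begin{proof}
(1) We distinguish three cases. The first two are classical.

{\bf Case 1.} $M$ has positive genus. Take two simple closed curves $c$, $c'$ which meet transversely at one point. The twists supported in an annulus about $c'$ realize all real values of $\langle{\rm Flux},c\rangle$.

{\bf Case 2.} $M$ has two ends of infinite area. Take a compact $1$-manifold $c$ which divides $M$ into two parts, each containing one of these ends. Then $\langle{\rm Flux}(f),c\rangle$ is the net area which $f$ carries across $c$. Any real amount of area can be carried from one of the two ends to the other by an element of $G$ (Yagasaki \cite{Y}). So this homomorphism is surjective.

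{\bf Case 3.} $M$ is planar and has at most one end of infinite area. Write $M=S^2-E$, where $E$ is compact and totally disconnected. Let $x_\infty\in E$ be the end of infinite area if there is one, and any end otherwise. On the open disc $P=S^2-\{x_\infty\}$ put $\mu(X)=\int_{X\cap M}\Omega$. This measure is finite on compact sets, has no atoms and is positive on nonempty open sets. Let $T=\mu(P)$.

Since $E$ is totally disconnected, $P$ is exhausted by nested closed discs whose boundaries are smooth circles in $M$. Take disjoint closed annular neighborhoods $N_j\subset M$ of these circles. Let $a_j<b_j$ be the measures of the discs in $P$ bounded by the two components of $\partial N_j$. Map each $N_j$ onto $\{a_j\le p\le b_j\}$ by an area-preserving diffeomorphism, with consistent orientations. By Fact~\ref{fact_area}\,(1) these maps extend over the complementary disc and annuli to a measure-preserving homeomorphism $P\to P_T$.

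Each $f\in G$ extends to a homeomorphism of $P$ preserving $\mu$. We obtain a homomorphism $G\to\cH(T)$, which we compose with $\Theta$. Choose a smooth function $\rho$ supported in $\bigcup_j(a_j,b_j)$ such that $\frac1{b_j}\int_0^{b_j}\rho\to\infty$. The twists $t_{s\rho}$ $(s\in\IR)$ form a flow in $G$. By Theorem~\ref{thm_theta}\,(2) their images form a line in $V_T$. A linear projection of $V_T$ onto this line gives the required homomorphism.

(2) The end has a neighborhood $U$ which can be identified with $\{1\le p<T\}\subset P_T$ by an area-preserving diffeomorphism, for some $T\le\infty$. Let $f\in{\rm Ker}\,{\rm Flux}$. For $R$ near $T$ we have $f(\{p\ge R\})\subset U$. Since the flux of $f$ through $L_R$ vanishes, $f(L_R)$ bounds a disc of area $R$ in $P_T$. By the Schoenflies theorem and Fact~\ref{fact_area}\,(1), the restriction of $f$ to $\{p\ge R\}$ extends to some $\hat f\in\cH(T)$.

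The element $\hat f$ is unique modulo $\cH_c(T)$. So $f\mapsto\Theta(\hat f)$ is a homomorphism. The smooth twists supported in $\{p>1\}$ belong to ${\rm Ker}\,{\rm Flux}$, and by Theorem~\ref{thm_theta}\,(2) they realize every class in $V_T$.
\end{proof}

\section{Symplectomorphism groups in higher dimensions}

\subsection{Open balls} \mbox{}

For a time-dependent Hamiltonian $F$ let $\phi_F^t$ $(0\le t\le1)$ be its flow. The Hamiltonians
\[ (F\#F')_t=F_t+F'_t\circ(\phi_F^t)^{-1}\qquad\text{and}\qquad\overline F_t=-F_t\circ\phi_F^t \]
generate the product and the inverse of the flows.

\begin{fact}\label{fact_clifford}
Give $\IC P^n$ the Fubini--Study form for which a line has area $T$, and let $L$ be the Clifford torus. Its Floer homology is nonzero \cite{Cho}. The spectral invariant $\ell_L$ of the unit has the following properties, for all smooth $F,F':[0,1]\times\IC P^n\to\IR$.
\begin{enumerate}
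\item $|\ell_L(F)-\ell_L(F')|\le\max|F-F'|$. If the symplectic form and $F$ are both multiplied by $s>0$, then so is $\ell_L(F)$.
\item $\ell_L(F\#F')\le\ell_L(F)+\ell_L(F')$.
\item $\ell_L(F)=c$ if $F$ is equal to the constant $c$ on $[0,1]\times L$.
\item $\ell_L(F)$ is the action of a capped trajectory of $F$ from $L$ to $L$. The areas of two cappings of a trajectory differ by an element of $\frac{T}{n+1}\IZ$.
\item $\ell_L(F)+\ell_L(\overline F)\le C_nT$, where $C_n$ depends only on $n$.
\end{enumerate}
Properties (1)--(4) are due to Leclercq and Zapolsky \cite{LZ}. They also bound $\ell_L$ from above by the Hamiltonian spectral invariant of the fundamental class. For that invariant (5) is due to Entov and Polterovich \cite{EP} (see also \cite{KS}).
\end{fact}

\begin{setting}\label{setting_ball}
Let $B^{2n}=\{z\in\IC^n\mid\pi|z|^2<1\}$. Let $\cP$ be the group, under $\#$, of all smooth Hamiltonians on $[0,1]\times B^{2n}$ whose flows consist of diffeomorphisms of $B^{2n}$. Then $\Symp(B^{2n})_0$ is the image of the homomorphism $H\mapsto\phi_H^1$ on $\cP$.

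For $\frac n{n+1}<a<1$ put $T(a)=\frac{n+1}n\,a\in(1,2)$ and
\[ \Lambda_a=\{z\mid\pi|z_1|^2=\dots=\pi|z_n|^2=a/n\}\subset B^{2n}. \]
In $\IC P^n$ with lines of area $T(a)$, the complement of a hyperplane is the ball $\{\pi|z|^2<T(a)\}$. This ball contains $B^{2n}$, and $\Lambda_a$ is the Clifford torus.
\end{setting}

\begin{thm}\label{thm_ball}
In Setting~{\rm\ref{setting_ball}}: There is a surjective homomorphism $\Symp(B^{2n})_0\to V_1$. For any smooth function $v$ on $[0,1)$, it sends the time-one map of the Hamiltonian $v(\pi|z|^2)$ to the class of $v$.
\end{thm}

\begin{proof}
(1) Let $H\in\cP$. Take a Hamiltonian $F$ with compact support in $B^{2n}$ which agrees with $H$ near the compact set $\{(t,\phi_H^t(x))\mid t\in[0,1],\ x\in\Lambda_a\}$. Put $\ell_a(H)=\ell_{\Lambda_a}(F)$.

If $F'$ is another choice, then $\overline F\#F'$ and $\overline{F'}\#F$ vanish on $\Lambda_a$. By Fact~\ref{fact_clifford}\,(2), (3) the two choices give the same value. A single $F$ serves for all $a$ near a given one. So $\ell_a(H)$ is continuous in $a$, by rescaling and Fact~\ref{fact_clifford}\,(1).

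(2) Let $H,H'\in\cP$. If $F$ and $F'$ agree with $H$ and $H'$ on large enough compact sets, then $F\#F'$ is an admissible choice for $H\#H'$. By Fact~\ref{fact_clifford}\,(2), (5), as in Lemma~\ref{lem_defect},
\[ |\ell_a(H\#H')-\ell_a(H)-\ell_a(H')|\le2C_n. \]
Hence $H\mapsto[a\mapsto\ell_a(H)]$ is a homomorphism $\cP\to V_1$.

(3) Suppose $\phi_H^1=\id$. Every trajectory of $H$ is then closed. Their actions, computed with cappings in $B^{2n}$, are all equal to one number $\sigma$, because they form a connected family of critical points of the action functional. By Fact~\ref{fact_clifford}\,(4),
\[ \ell_a(H)=\sigma+m(a)\,\frac an,\qquad m(a)\in\IZ. \]
By continuity $m(a)$ is constant, so $\ell_a(H)$ is bounded. Thus the homomorphism in (2) descends to $\Symp(B^{2n})_0$.

(4) The flow of $H=v(\pi|z|^2)$ preserves the spheres about $0$, so $H\in\cP$. By Fact~\ref{fact_clifford}\,(3) we have $\ell_a(H)=v(a)$. Every class in $V_1$ has a representative which is smooth on $[0,1)$.
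\end{proof}

\subsection{Euclidean spaces} \mbox{}

The group $\Symp(\IR^{2n})$ deformation retracts onto $U(n)$. So an action of a surface group on $\IR^{2n}$ by symplectomorphisms has a first Chern number, which is the Euler number when $n=1$. The next example shows that Theorem~\ref{thm_MW} is special to the plane.

\begin{example}\label{exp_chern}
Suppose $n\ge2$ and $m\in\IZ$, and write $z_2=x+iy$. Let
\[ F=m\pi|z_1|^2\qquad\text{and}\qquad K=xF, \]
and let $\tau$ be the translation $x\mapsto x+1$. The flow of $K$ preserves $x$ and $|z_1|$, so it is complete. Since $K\circ\tau=K+F$ and $\{K,F\}=0$, we have
\[ \tau^{-1}\phi_K^t\,\tau=\phi_K^t\,\phi_F^t. \]
The path $\phi_F^t$ $(0\le t\le1)$ is a loop in $U(n)$, and it represents $\pm m$ times the generator of $\pi_1(U(n))$. Hence $\tau$ and $\phi_K^1$ commute, and the commutator of their lifts to the universal cover is this loop or its inverse. The resulting action of $\IZ^2$ has first Chern number $\pm m$.
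\end{example}

\end{document}
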